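\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{main}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remm}{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\p}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{Monodromy and the Classical Knot Concordance Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

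Let $\mathcal C$ denote the topological concordance group of knots in $S^3$. We prove that if a fibered knot vanishes in $\mathcal C$, then the pseudo-Anosov part of its monodromy must compress or cancel. One consequence is that slice implies homotopy-ribbon for every fibered knot whose Alexander polynomial has no repeated factor modulo~$2$.

Throughout, {\it slice\/} means topologically slice. A slice disk is {\it homotopy-ribbon\/} if the knot group maps onto the group of the disk exterior. The topological slice-ribbon problem asks whether every slice knot bounds such a disk. If $K$ is fibered, its zero surgery $M_K$ is the mapping torus of a homeomorphism $f$ of a closed surface $\Sigma$, the {\it closed monodromy}. We say that $f$ {\it compresses\/} if it extends over a compression body other than $\Sigma\times I$.

Casson and Gordon \cite{CG} proved that if $K$ is homotopy-ribbon then $f$ extends over a handlebody. They also proved that such an extension gives a smooth homotopy-ribbon disk in a homotopy $4$-ball. Their theorem, together with Bonahon's theory of cobordism of surface automorphisms \cite{Bo}, underlies work of Miyazaki \cite{Mi}, Baker \cite{Ba} and Agol--Ren \cite{AR}. All of that work needs a ribbon hypothesis. The hypothesis has been removed for particular knots and families by computing Casson--Gordon invariants \cite{KL,HKL,CKP} or, in the smooth category, Floer homology \cite{DKMPS}. Here we remove it for the whole pseudo-Anosov part of the theory.

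The {\it pseudo-Anosov part\/} of a surface homeomorphism is the union of the pseudo-Anosov pieces in its Nielsen--Thurston decomposition. Closed tori are not counted.

\begin{main}
Let $K$ be a fibered slice knot. Its closed monodromy extends over a compression body $C$, possibly a product, such that the pseudo-Anosov part of the inner boundary $\p_-C$ has a free orientation-reversing involution commuting with the monodromy up to isotopy.
\end{main}

Thus whatever pseudo-Anosov part survives compression bounds an $I$-bundle. The theorem and its proof have the following consequences.

\begin{thmA}
If $K$ is a fibered slice knot and $M_K$ is hyperbolic, then the closed monodromy of $K$ compresses.
\end{thmA}

Compressibility of a pseudo-Anosov map is decidable \cite{CL}, so this is an effective obstruction to slicing.

\begin{thmB}
Let $K$ be a fibered knot with Alexander polynomial $\Delta$. Suppose either that
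\begin{enumerate}
\item[(i)] $\Delta$ has no repeated factor modulo $2$, or that
\item[(ii)] $\Delta\doteq q(t)q(t^{-1})$ with $q$ irreducible and not reciprocal, and $\Delta$ is not a polynomial in $t^w$ for any $w\ge2$.
\end{enumerate}
Then $K$ is slice if and only if its closed monodromy extends over a handlebody. In that case $K$ is homotopy-ribbon, and is smoothly slice in a homotopy $4$-ball.
\end{thmB}

For these knots, therefore, smooth invariants such as $\tau$ and $\Upsilon$ obstruct {\it topological\/} sliceness.

\begin{thmC}
Let $K_1,\dots,K_n$ be hyperbolic fibered knots with irreducible Alexander polynomials. If $K_1\#\cdots\#K_n$ is slice, then the $K_i$ can be arranged in pairs $\{J,-J\}$.
\end{thmC}

So two such knots are concordant only if they are isotopic, and each has infinite order in $\mathcal C$ unless it is negative amphichiral. With ``homotopy-ribbon'' in place of ``slice'', this is due to Miyazaki \cite{Mi}.

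We start from the higher-order metabolizers of Cochran, Orr and Teichner \cite{COT1}. The standing difficulty is that there are infinitely many of these, over coefficient rings that depend on the unknown disk. In \cite{COT2} it was avoided by using knots with unique metabolizers, and in \cite{CT} by counting ranks. We instead go to the end of the derived series. There the slice disk gives an orderable group $\Pi$ and one invariant Lagrangian over a skew field. The planarity argument of \cite{CG} shows that the kernel of $\pi_1\Sigma\to\Pi$ comes from a compression body. The real problem is the case of no kernel, when the $\Pi$-cover of $\Sigma$ is a union of planes. We show that the Lagrangian can connect two planes only if some lift of a power of $f$ preserves both, and that such connections are arranged in a tree. A twisted $L^2$-signature, defined using this tree, then gives a contradiction.

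\begin{remm}
We do not prove that {\it every\/} fibered slice knot is homotopy-ribbon. The Main Theorem says nothing about tori, finite order pieces, or twisting along reducing curves, and the $I$-bundle it provides may be twisted.
\end{remm}

\section{Ordered groups and Lagrangians}\label{sec2}

Let $W$ be a compact, connected, oriented $4$-manifold with an epimorphism $\deg:\pi_1W\to\Z$ such that $H_*(W;\Q(t))=0$. Suppose that $\p W$ is the mapping torus of a homeomorphism $f$ of a closed, possibly disconnected, surface $\Sigma$, and that $\deg$ restricts to the class of the fibration. The exterior of a slice disk for a fibered knot is an example.

Let $W_\infty$ be the infinite cyclic cover and $G_0=\pi_1W_\infty$. Let $G_0/G_1$ be the largest torsion-free abelian quotient of $G_0$, and $G_0/G_2$ the largest torsion-free $2$-step nilpotent quotient. For $k\ge2$, following Harvey \cite{Ha}, let $G_{k+1}$ be the preimage in $G_k$ of the $\Z[G_0/G_k]$-torsion of $H_1(G_k)$. Set
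$$
\G=\pi_1W\big/\textstyle\bigcap_kG_k,\qquad \Pi=\ker(\deg:\G\to\Z).
$$
Let $N_k\subset\Pi$ be the image of $G_k$, and fix $t\in\G$ of degree one. Each $\Pi/N_k$ is poly-torsion-free-abelian, so its group ring has a skew field of fractions $\K_k$ \cite{COT1}.

Let $\Omega$ be the compact space of bi-invariant orders on $\Pi$ in which every $N_k$ is convex. Conjugation by $t$ acts on $\Omega$. For $o\in\Omega$, the Malcev--Neumann series with well-ordered support form a skew field $\Q((\Pi))_o$. For a subgroup $B\subset\Pi$, let $\D_B$ be the skew subfield generated by $B$, and put $\D=\D_\Pi$. We need four facts.

\begin{enumerate}
\item[(2.1)] $\D_B$ does not depend on the order, and automorphisms of $B$ and the involution $g\mapsto g^{-1}$ extend to it \cite{Hu}. It embeds, as does its analogue with real coefficients, in the algebra $\UU B$ of affiliated operators \cite{JL}.
\item[(2.2)] $\Omega$ is non-empty, and finitely generated subgroups of $\Pi$ are residually finite.
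\item[(2.3)] The rank over $\D$ of a matrix over $\Q\Pi$ equals its rank over $\K_k$ for all large $k$.
\item[(2.4)] If the expansion of $y\in\D$ in some $o\in\Omega$ is supported in a subgroup $B$, then $y\in\D_B$.
\end{enumerate}
The last three are proved in Section~\ref{app}.

Consider any closed oriented surface $\Sigma$ with an orientation-preserving homeomorphism $f$ whose mapping torus maps to $B\G$ over $S^1$. This determines a $\Pi$-cover $\widetilde\Sigma$ on which $\G$ acts, with $t$ covering $f$. So $\G$ acts semilinearly on the left $\D$-vector space
$$
H_1(\Sigma;\D)=H_1\bigl(\D\otimes_\Pi C_*(\widetilde\Sigma)\bigr),
$$
which carries a non-singular intersection form $\lambda$. We call $\Sigma$ {\it admissible\/} if the invariant subspace
$$
L=\ker\bigl(H_1(\Sigma;\D)\to H_1(\Pi;\D)\bigr)
$$
is a Lagrangian for $\lambda$.

\setcounter{thm}{4}
\begin{prop}\label{lagr}
The fiber of $\p W$ is admissible.
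\end{prop}

\begin{proof}
By Strebel's theorem \cite{St} for the group $\Pi/N_k$, a square matrix over $\Z[\G/N_k]$ that is non-singular over $\Q(t)$ is injective. So $H_*(W_\infty;\K_k)$ is a torsion module over the principal ideal domain $\K_k[t^{\pm1}]$. Duality and universal coefficients give
$$
\dim H_i(W_\infty,\p W_\infty;\K_k)=\dim H_{3-i}(W_\infty;\K_k)<\infty.
$$
By the exact sequence of the pair, the kernel $L_k$ of $H_1(\Sigma;\K_k)\to H_1(W_\infty;\K_k)$ has half dimension. For $k\ge2$, the definition of $G_{k+1}$ gives $H_1(W_\infty;\K_k)=H_1(\Pi;\K_k)$.

The surface $\Sigma$ bounds a compact $3$-manifold $Y$ in $W_\infty$. Let $Z\supset Y$ be any finite complex over which the map to $B\Pi$ extends. Over $\K_k$, the kernel of $H_1(\Sigma)\to H_1(Z)$ lies between the kernel for $Y$ and $L_k$, so it has half dimension. By (2.3) the same holds over $\D$. Taking the union over all $Z$, we find that $L$ is the kernel of $H_1(\Sigma;\D)\to H_1(Y;\D)$, which is a Lagrangian.
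\end{proof}

Expanding coefficients in an order $o$ turns a cycle over $\D$ into a locally finite cycle in $\widetilde\Sigma$. The involution reverses the order. Hence the constant term in the $o$-expansion of $\lambda(u,u')$ is the intersection number of the $o$-expansion of $u$ with the expansion of $u'$ in the opposite order.

\section{Compression bodies and $I$-bundles}\label{sec3}

This section contains two consequences of the isotropy of $L$. They play the roles of the loop theorem and the annulus theorem.

\begin{prop}\label{loop}
Let $\Sigma$ be admissible. Every component of $\widetilde\Sigma$ is planar. For any connected subsurface $F$, the kernel of $\pi_1F\to\Pi$ is normally generated by finitely many disjoint simple closed curves. If $\Sigma$ is connected, $f$ extends over a compression body $C$ such that $\p_-C$ is admissible and each of its components injects into $\Pi$.
\end{prop}

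\begin{proof}
Closed curves in $\widetilde\Sigma$ represent elements of $L$, so their intersection numbers vanish. This is planarity. By Maskit's theorem \cite{Ma}, the group of a regular planar cover of a compact surface is normally generated by powers of finitely many disjoint simple closed curves. As $\Pi$ is torsion-free, the curves themselves lie in the kernel.

For $F=\Sigma$ these curves determine a compression body $C$ with $\pi_1C\subset\Pi$. The kernel of $\pi_1\Sigma\to\pi_1C$ is $f$-invariant, so $f$ extends over $C$ by Dehn's lemma. The map to $B\G$ extends over the mapping torus of $C$. The map $H_1(\Sigma;\D)\to H_1(C;\D)$ is onto. So a class in $H_1(\p_-C;\D)$ dies in $\Pi$ exactly when it is homologous in $C$ to an element of $L$. These classes form the composite of $L$ with the Lagrangian relation defined by $C$, and hence form a Lagrangian.
\end{proof}

A {\it decomposition\/} of an admissible $\Sigma$ is an $f$-invariant multicurve, possibly empty, such that:
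\begin{itemize}
\item each curve and each complementary piece has non-trivial image in $\Pi$;
\item the first return map of each piece is isotopic either to a map of finite order or to a pseudo-Anosov map;
\item each pseudo-Anosov piece injects into $\Pi$.
\end{itemize}
Fix a decomposition. A {\it sheet\/} is a component of the preimage in $\widetilde\Sigma$ of a piece. A sheet over a pseudo-Anosov piece is a {\it plane}; we identify its interior with $\mathbb H^2$ using a finite area metric. Write $\G_P$ and $\Pi_P$ for stabilizers. If $P$ is a plane, then by Thurston's theorem $\G_P$ is the group of a finite volume hyperbolic $3$-manifold, with fiber group $\Pi_P$. The curves of the decomposition are $\D$-acyclic, so $H_1(\Sigma;\D)$ is the orthogonal sum of the homologies of the pieces.

\begin{prop}\label{annulus}
Let $P$ be a plane.
\begin{enumerate}
\item[(a)] The centralizer in $\G_P$ of any $e\in\Pi-\{1\}$ is abelian.
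\item[(b)] There is at most one plane $Q\ne P$ with $\G_P\cap\G_Q$ non-abelian. For such a $Q$ we have $\G_P=\G_Q$, and there is an orientation-reversing $\Pi_P$-equivariant homeomorphism $P\to Q$.
\end{enumerate}
\end{prop}

We call such a $Q$ the {\it partner\/} of $P$.

\begin{proof}
Fix an order and a point $p\in P$. For $1\ne c\in\Pi_P$ put $v_c=(1-c)^{-1}[p,cp]$. Then $\p v_c=-p$, so $u_P(c,d)=v_c-v_d$ is a cycle. Moving $p$ changes every $v_c$ by the same path. Hence the image of $u_P(c,d)$ in $H_1(\Pi;\D)$ depends only on $c$ and $d$. If $c$ commutes with $e\neq1$, the resulting torus makes $v_c$ homologous to $v_e$ in $B\Pi$. Thus
\begin{align*}
u_P(c,d)&\in L&&\text{if $c$ and $d$ both commute with $e$,}\\
u_P(c,d)-u_Q(c,d)&\in L&&\text{if $c,d\in\Pi_P\cap\Pi_Q$.}
\end{align*}

Suppose $c,d>1$ are hyperbolic. Then $u_P(c,d)$ expands to a line joining their attracting fixed points. In the opposite order it expands to a line joining their repelling fixed points. In a non-abelian subgroup $S\subset\Pi_P$, the attracting points of positive elements form an $S$-invariant set, so they are dense in the limit set of $S$. So are the repelling points. Consequently, if an axis of $S$ crosses an axis of another non-abelian subgroup $S'$, there are $c,d\in S$ and $c',d'\in S'$ for which the two lines have intersection number $\pm1$.

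A non-abelian subgroup of $\G_P$ meets $\Pi_P$ in a non-abelian subgroup $S$. Let $l$ be the axis of a hyperbolic element of $S$. Its $\G_P$-translates project to closed geodesics filling an invariant subsurface, which must be the whole piece. So any two translates of $l$ are joined by a chain of translates, each crossing the next.

If $S$ centralized $e$, one such crossing would contradict the isotropy of $L$. This proves (a). Now suppose $S\subset\Pi_Q$. If $hl$ crosses $h'l$, the intersection in $P$ must be cancelled in another plane, so $hQ=h'Q$. Hence $\G_P\subset\G_Q$, and equality follows by symmetry. Peripheral elements of $\Pi_P$ are those centralized by an element of $\G_P$ of non-zero degree. So the identity $\Pi_P=\Pi_Q$ is induced by a homeomorphism. It reverses orientation because the intersection numbers cancel. Finally, if $Q'$ were a second partner, then $u_P(c,d)-u_Q(c,d)$ and $u_P(c',d')-u_{Q'}(c',d')$ could be chosen to have intersection number $\pm1$.
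\end{proof}

Write $H_1(\Sigma;\D)=V\oplus V'$, where $V'$ comes from the planes that have partners and $V$ from the other sheets. Exchanging partners is a linear involution of $V'$ that changes the sign of $\lambda$. Its $(-1)$-eigenspace is a Lagrangian of $V'$ contained in $L$. Therefore
\begin{equation}\label{unpaired}\tag{3.3}
L\cap V\text{ is a $\G$-invariant Lagrangian of }V.
\end{equation}

\section{Periodic configurations}\label{sec4}

Call a tuple of elements of $\G$-sets {\it periodic\/} if some element of non-zero degree fixes all its entries. We first show that invariant subspaces only see periodic tuples. We then show that planes cannot lie on essential cycles of periodic pairs.

Let $\X$ be a $\G$-set with finitely many $\Pi$-orbits. A $\D$-vector space with a semilinear $\G$-action is {\it graded by $\X$} if it has the form $\bigoplus\D\otimes_{\D_{\Pi_P}}U_P$. Here there is one summand for each $\Pi$-orbit, each $U_P$ is finite dimensional, and $\g U_P=U_{\g P}$, where $U_{gP}=g\otimes U_P$ for $g\in\Pi$. For example, $H_1(\Sigma;\D)$ is graded by the sheets.

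There may be no $t$-invariant order, so we use a random one. Fix a $t$-invariant ergodic probability measure on $\Omega$. Let $\kk$ be obtained from $\Q$ by adjoining a countable set of variables permuted by $\G$. We adjoin more when needed. Let $\kk((\Pi))_o$ be the skew series field.

A {\it family\/} consists of a $d$-dimensional $\kk((\Pi))_o$-space for almost every $o$, with semilinear bijections $t$ from the space over $o$ to the space over $to$. A {\it morphism\/} is a collection of linear maps commuting with $t$. All matrices are required to be Borel functions of $o$, and null sets are ignored. Arithmetic of series and Gaussian elimination are Borel operations. By ergodicity, a morphism has constant rank. So families form an abelian category in which every object has finite length.

Gradings of families are defined as before, using $\kk((\Pi_P))_o$. Extension of scalars turns graded $\D$-spaces into graded families. Splitting series along cosets gives a $\kk$-linear projection $p_P$ of a graded family for each $P\in\X$.

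\begin{lem}\label{wander}
Let $Y_i:U_{i-1}\to U_i$, $1\le i\le m$, be Borel linear maps between graded families. For $\tau=(P_0,\dots,P_m)$ put
$$
Y_\tau=p_{P_m}Y_m\,p_{P_{m-1}}\cdots p_{P_1}Y_1\,p_{P_0}.
$$
Suppose that $\g Y_\tau\g^{-1}=Y_{\g\tau}$ for all $\g\in\G$, as is automatic for morphisms. If $\tau$ is not periodic, then $Y_\tau=0$ almost everywhere.
\end{lem}

\begin{proof}
Adjoin new variables $z^{(i)}_P$ for $0<i<m$. For a tuple $\tau'$ let $z_{\tau'}$ be the product of the variables of its intermediate entries. The orbits $t^j\Pi\tau$ are distinct, so for $\zeta\in\Q^*$ we may define
$$
Y(\zeta)=\sum_{j\in\Z}\zeta^j\sum_{\tau'\in t^j\Pi\tau}z_{\tau'}Y_{\tau'}.
$$
This selects and rescales terms in the product of the matrices of the $Y_i$. It therefore converges, and it is linear over $\kk((\Pi))_o$. If $Y_\tau\ne0$, then $Y(\zeta)\ne0$, since the variables prevent cancellation. Moreover $Y(\zeta)t=\zeta tY(\zeta)$. So $Y(\zeta)$ is a non-zero morphism $U_0\to U_m\langle\zeta\rangle$, where $\langle\zeta\rangle$ means that $t$ is replaced by $\zeta t$.

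Let $\zeta$ run through the powers of $2$. There are only finitely many composition factors, so some simple family $U$ is isomorphic to $U\langle2^r\rangle$ with $r\ne0$. The $2$-adic Gauss valuation of the leading coefficient is a $t$-invariant homomorphism $\kk((\Pi))_o^*\to\Z$. Apply it to the Dieudonn\'e determinant of the isomorphism. The result is a measurable function $\delta:\Omega\to\Z$ with $\delta(to)=\delta(o)+r\dim U$. This contradicts Poincar\'e recurrence.
\end{proof}

Suppose $\X$ has a $\G$-invariant partition. Adjoin a variable for each class, and let $z$ multiply the $P$-component of a graded family by the variable of the class of $P$. This is a morphism. Choose a basis $e_i\in U_{P_i}$, and write a subfamily $N$ in reduced echelon form, with rows $e_i+\sum_jy_{ij}e_j$. The condition $zN\subset N$ reads $z_iy_{ij}=y_{ij}z_j$. It says that $y_{ij}$ is supported on those $g$ for which $gP_j$ and $P_i$ lie in the same class. We then say that $N$ {\it splits\/} along the partition; it is preserved by projection to each class.

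Apply this to the partition into points. It shows that {\it a subfamily preserved by all endomorphisms is graded}.

\begin{lem}\label{split}
Any subfamily $N$ of a graded family $U$ splits along the equivalence relation generated by the periodic pairs.
\end{lem}

\begin{proof}
Let $z$ be the operator belonging to this partition. The socle series of $U$ is graded, and its quotients $U^j$ are semisimple. Choose morphisms $\pi_j$ projecting $U^j$ onto the corresponding quotient of $N$. By Lemma~\ref{wander} they commute with $z$.

Identify $U$ with $\bigoplus U^j$ by a graded linear map, which need not commute with $t$, and put $\pi=\bigoplus\pi_j$. Then $N$ is the graph of a map $h:\operatorname{im}\pi\to\ker\pi$ that lowers the filtration. In these coordinates, the morphism $N\to U/N$ induced by $z$ is $zh-hz$.

Suppose this is non-zero. Its component that lowers the filtration least is a non-zero morphism of associated graded objects. Using $\pi$, regard it as an endomorphism of $\bigoplus U^j$. By Lemma~\ref{wander} it has no blocks between different classes. Being a commutator with $z$, it has no blocks within a class. This contradiction shows that $zN\subset N$.
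\end{proof}

Return to a decomposed admissible surface. A {\it node\/} is either a plane without a partner or an element of $\Pi-\{1\}$. The group $\G$ acts on nodes, on the second kind by conjugation. Let $\mathcal G$ be the graph in which two distinct nodes are adjacent if they form a periodic pair.

A {\it gate\/} of a plane $P$ is a maximal abelian subgroup of $\G_P$ that is not contained in $\Pi$. It is either cyclic or a cusp group $\Z^2$, and distinct gates intersect trivially. If a node $Q$ is adjacent to the node $P$, then $\G_P\cap\G_Q$ is abelian by Proposition~\ref{annulus}. So it lies in a unique gate $x_P(Q)$.

\begin{prop}\label{cycle}
If $P$ is a plane and $P,Q_1,\dots,Q_n$ is an embedded cycle in $\mathcal G$, then $x_P(Q_1)=x_P(Q_n)$.
\end{prop}

The proof uses the following lemma, which is proved in Section~\ref{app}. We write $hx$ for the conjugate $hxh^{-1}$ of a gate.

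\begin{lem}\label{nocut}
Let $P$ be a plane, and fix an order. Let $x_1\ne x_2$ and $x$ be gates of $P$, and let $A_i\subset x_i$ be subgroups not contained in $\Pi$. Suppose $\varphi:\G_P\to\kk$ satisfies:
\begin{enumerate}
\item[(a)] for all $h,h'\in\G_P$, the set $\{\s\in\Pi_P\mid\varphi(\s h)\ne\varphi(\s h')\}$ is well-ordered;
\item[(b)] $\varphi$ is constant on each coset $hA_i$, except possibly when both $hx_i=x$ and $A_i\supset x_i\cap\Pi$.
\end{enumerate}
Then $\varphi|_{\Pi_P}$ is constant outside a well-ordered set.
\end{lem}

We also need a concrete description of cohomology. Call $\al:\Pi\to\kk$ {\it tame\/} if $\{g\mid\al(gs)\ne\al(g)\}$ is well-ordered for every $s\in\Pi$. Cochains on the universal cover of $B\Pi$ with well-ordered support on each orbit compute cohomology with coefficients in $\kk((\Pi))_o$. So $H^1(\Pi;\kk((\Pi))_o)$ consists of the tame functions, modulo those that are constant outside a well-ordered set.

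A decreasing sequence meets a well-ordered set finitely often. So for $c>1$, the sequence $\al(c^{-n}g)$ is eventually a constant, independent of $g$. Denote it by $\al[c]=\al[c^{-1}]$. It has three properties.
\begin{itemize}
\item The difference $\al[c]-\al[d]$ is the value of $\al$ on the cycle $v_c-v_d$.
\item If $c,d>1$ commute, then $\al[c]=\al[d]$. Indeed, a well-ordered set contains only finitely many of the elements $c^{-m}d^{-n}$ with $m,n\ge0$.
\item We have $\al[gcg^{-1}]=\al(g)$ for all $g$ outside a well-ordered set. Indeed, an exceptional $g$ has some $gc^{-n}$ in a fixed well-ordered set, and a product of two well-ordered sets is well-ordered.
\end{itemize}
Say that $\al$ is {\it trivial\/} on a plane $Q$ if $\al|_{\Pi_Q}$ is constant outside a well-ordered set. Then $\al[c]$ is the same for all $1\ne c\in\Pi_Q$, and we denote it by $\al[Q]$.

\begin{proof}[Proof of Proposition \ref{cycle}]
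Choose a counterexample of least length, and among these one with the fewest planes. It has no chords, since a chord would produce a shorter counterexample. No three of its nodes form a periodic triple: for $n>2$ there would be a chord, and for $n=2$ the two gates would agree.

At {\it every\/} plane of the cycle, the two neighbors have different gates. For suppose they shared a gate $y$. If $y$ were cyclic, we would have a periodic triple. If $y\cong\Z^2$, we could replace the plane by a generator of $y\cap\Pi$. This generator is not already in the cycle, or there would again be a chord or a periodic triple. So any plane of the cycle can play the role of $P$.

We shall find a tame function that is non-trivial on a plane of the cycle, but is constant along most translates of the rest of the cycle. This will contradict Lemma~\ref{nocut}.

Let $\X$ be the set of $\G$-translates of the planes in the cycle. Let $U$ be the family graded by $\X$ that is formed from their first cohomology. Let $N\subset U$ be the image of $H^1(\Pi)$. It is non-zero, because $L$ does not contain the homology of any pseudo-Anosov piece.

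Let $\mathcal E$ be the set of translates $a=(Q,Q')$ of the oriented edges of the cycle for which $\Pi_Q\cap\Pi_{Q'}=1$. Across any other edge, $\al[Q]=\al[Q']$ whenever both are defined. For $a\in\mathcal E$ choose, $\Pi$-equivariantly, non-trivial elements $c_a\in\Pi_Q$ and $c'_a\in\Pi_{Q'}$. If $Q$ is an element of $\Pi$, take $c_a=Q$. If $Q$ is a plane and $x_Q(Q')$ is a cusp group, take a generator of $x_Q(Q')\cap\Pi$. Do the same for $Q'$. Define
$$
d\al(a)=\al[c'_a]-\al[c_a].
$$
This is a linear map from $H^1(\Pi)$ to the graded family of functions on $\mathcal E$ with well-ordered support. Like restriction to $U$, it is the transpose of a map defined over $\D$. If $\al$ is trivial on the planes of $a$, then $d\al(a)=\al[Q']-\al[Q]$ involves no choices.

\smallskip\noindent{\it Step 1: $d$ factors through $N$.}
Consider the functions $d\al$ with $\al$ trivial on all planes in $\X$. They form a subfamily, and each sums to zero around the cycle. Stabilizers of elements of $\mathcal E$ are cyclic, so forming a periodic pair is already an equivalence relation on $\mathcal E$. Different edges of the cycle are inequivalent, as there are no periodic triples. By Lemma~\ref{split} we may project to a single class before summing. So these functions vanish on each edge of the cycle, and hence on all of $\mathcal E$.

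\smallskip\noindent{\it Step 2: a class with small support.}
Let $N'\subset N$ be a simple subfamily. Let $E$ be the sum of all subfamilies of $U$ isomorphic to $N'$. It is preserved by endomorphisms, so it is graded.

Consider all $Y_\tau$, formed from endomorphisms of $E$, that do not vanish almost everywhere. We allow $m=0$. By Lemma~\ref{wander} each such $\tau$ is periodic. By Proposition~\ref{annulus} its stabilizer $\G_\tau$ is either $\G_{P_0}$, or $\Z^2$, or $\Z$. Choose $Y_\tau$ with $\G_\tau$ as late as possible in this list. Since $E$ is a finite sum of copies of $N'$, there is a morphism $Y:E\to N'$ with $YY_\tau\ne0$.

If $p_QYY_\tau\ne0$, then by our choice the tuple $(\tau,Q)$ has a stabilizer of the same type. Therefore:
\begin{enumerate}
\item[(1)] A class in the image of $YY_\tau$ is trivial on every plane of $\X$ that is not fixed by a finite index subgroup of $\G_\tau$.
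\end{enumerate}
Suppose that (1) applies to the planes of an edge $a$. Then $p_a\,d\,YY_\tau$ involves no choices, so it satisfies the equivariance hypothesis of Lemma~\ref{wander}. The same is true if (1) fails only at an end of $a$ where the chosen element is the generator of a cusp. For such edges, Lemma~\ref{wander} gives:
\begin{enumerate}
\item[(2)] If $(\tau,a)$ is not periodic, then $d\al(a)=0$ for all $\al$ in the image of $YY_\tau$.
\end{enumerate}
Fix an order for which all these statements hold and $YY_\tau\ne0$. Fix a tame function $\al$ representing a non-zero element of the image.

\smallskip\noindent{\it Step 3: the contradiction.}
After translating and relabelling the cycle, we may assume that $\al$ is non-trivial on $P$. Put $R_1=Q_1$, $R_2=Q_n$ and $x_i=x_P(R_i)$. By (1), a finite index subgroup of $\G_\tau$ fixes $P$. So for $h\in\G_P$, no edge $(hQ_j,hQ_{j+1})$ forms a periodic tuple with $\tau$.

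Suppose first that $\G_\tau$ is non-abelian. Then $\G_\tau=\G_P$, and $\al$ is trivial on all other planes of $\X$. By (2), we have $\al[hR_1]=\al[hR_2]$ for all $h\in\G_P$. Call this value $\varphi(h)$. The function $\varphi$ is constant on all left cosets of $A_i=\G_P\cap\G_{R_i}$.

Now suppose that $\G_\tau$ is abelian, and let $x$ be the gate containing $\G_\tau\cap\G_P$. Any other plane of $\X$ to which (1) does not apply is adjacent to $P$ with gate $x$. The cycle has no chords. So among the $hQ_j$ such a plane can only be $hR_i$, with $hx_i=x$. Thus $\al[hR_i]$ is defined whenever $hx_i\ne x$, which holds for at least one $i$. When it holds for both, the two values agree by (2). Let $\varphi(h)$ be this value.

If $x_i$ is cyclic, put $A_i=\G_P\cap\G_{R_i}$. If $x_i$ is a cusp group, put $A_i=x_i$, and let $\ell_i$ generate $x_i\cap\Pi$. In that case apply (2) to the edge between $P$ and $hR_i$. It gives $\al[hR_i]=\al[h\ell_ih^{-1}]$ when $hx_i\ne x$. So in either case $\varphi$ is constant on $hA_i$ when $hx_i\ne x$.

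We have verified condition (b) of Lemma~\ref{nocut}. For fixed $h$, we have $\varphi(\s h)=\al(\s)$ for all $\s\in\Pi_P$ outside a well-ordered set. This gives condition (a). The lemma now says that $\al$ is trivial on $P$, a contradiction.
\end{proof}

\section{The Main Theorem}\label{sec5}

\begin{thm}\label{partner}
In a decomposed admissible surface, every plane has a partner. Consequently the union of the pseudo-Anosov pieces has a free orientation-reversing involution commuting with $f$ up to isotopy.
\end{thm}

\begin{proof}
Suppose that a plane $P$ has no partner.

Cut $\mathcal G$ open at its planes, replacing each plane by one vertex for each of its gates. Call the components of the result {\it clusters}. Form the bipartite graph whose vertices are the planes of $\mathcal G$ and the clusters, and whose edges are the gates. A circuit in this graph would give a path in $\mathcal G$ that leaves a plane by one gate and first returns by another. So by Proposition~\ref{cycle} the graph is a forest.

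Let $Q$ be a sheet over a finite order piece. Then $\G_Q$ has a central element $h$ of non-zero degree, so the non-trivial elements of $\Pi_Q$ lie in one cluster. We assign $Q$ to this cluster, which is fixed by $\Pi_Q$. If $\g\in\G_Q$ has non-zero degree, then some power of $\g$ centralizes a non-trivial element of $\Pi_Q$. Indeed, either $\langle\g,h\rangle$ meets $\Pi_Q$ non-trivially, or a power of $\g$ is a power of $h$. Hence two sheets contributing to $V$ that form a periodic pair belong to the same tree.

Let $B\subset\Pi$ be the stabilizer of the tree containing $P$. For each $\Pi$-orbit of sheets meeting this tree, choose the representative in the tree. By Lemma~\ref{split}, the Lagrangian \eqref{unpaired} splits along the trees. The entries of its echelon form involving our representatives are supported in $B$, so they lie in $\D_B$ by (2.4). Thus there is a union $F$ of pieces, including the piece under $P$, such that $H_1(F;\D_B)$ has a Lagrangian.

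Replace $B$ by a finitely generated subgroup over which all this is defined. By (2.2), $B$ has a finite index normal subgroup $B'$ in whose quotient the boundary curves of the piece under $P$ have large order. Then $F_0=(\Pi_P\cap B')\backslash P$ caps off to a closed surface $\widehat F_0$ of genus $g\ge2$. Let $F'\supset F_0$ be the $B/B'$-cover of $F$. Restricting scalars, we get a Lagrangian in $H_1(F';\D_{B'})$.

The group $B'$ acts on the tree, and the edge groups at $P$ are trivial or peripheral. Kill the other vertex groups and the stable letters of the quotient graph of groups. This gives a homomorphism $B'\to\pi_1\widehat F_0$. It is the obvious map on $F_0$, and is trivial on every other piece of $F'$. Compose it with a lifted Fuchsian representation to get $\rho:B'\to SL_2(\R)$.

The substitution $\sum a_bb\mapsto\sum a_b\rho(b)b$ is a ring homomorphism on series. It carries $\D_{B'}$ into the $2\times2$ matrices over its real analogue, and so by (2.1) into $M_2(\UU B')$. It respects involutions, if we use the symplectic adjoint on matrices. So the hermitian intersection form on $H_1(F';\UU B'\otimes\rho)$ has a Lagrangian, and its von Neumann signature is zero.

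On a piece where $\rho$ is trivial this form is hyperbolic. So the signature of $F_0$ is zero. Let $X$ be $F_0$ if this is closed, and otherwise its double. Map the double to $B'$ by folding, and extend $\rho$ trivially over the second half. The boundary curves are acyclic, so the twisted $L^2$-signature of $X$ is also zero. By Atiyah's $L^2$-index theorem \cite{At}, it equals the ordinary signature of $H^1(X;\rho)$. By Meyer's formula \cite{Me}, that signature is $\pm4$ times the Euler number of the flat plane bundle, namely $\pm4(g-1)$. This is a contradiction.

So partnership defines a $\G$-invariant pairing of all planes. It descends to an orientation-reversing involution of the pseudo-Anosov pieces, commuting with $f$ up to isotopy. On a piece paired with itself, the involution is realized by Nielsen's theorem. It is free because $\Pi$ is torsion-free.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
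Apply Propositions~\ref{lagr} and~\ref{loop} to the exterior $W$ of a slice disk. Torus components of $\p_-C$ are $\D$-acyclic and can be discarded. The canonical reducing curves give a decomposition of what remains. Now apply Theorem~\ref{partner}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We must exclude a free involution, and for this we use a finite cover. Let $g\ge2$ be the genus of $\Sigma$. Put $\Phi=[G_0,G_0]G_0^2$ and $G_0'=[\Phi,G_0]\Phi^2$. Since $H_*(W_\infty;\F_2)$ is finite dimensional, $G_0/G_0'$ is a finite $2$-group. The corresponding cover of $W_\infty$ therefore also has finite dimensional mod $2$ homology. So Section~\ref{sec2} applies to the cover of $W$ with group $G_0'\rtimes\Z$. Let $\Pi'$ be the resulting group, and put $\Pi^+=G_0/\ker(G_0'\to\Pi')$.

Each component of the $\Pi^+$-cover of $\Sigma$ is planar. Suppose $\pi_1\Sigma\to\Pi^+$ has a kernel. By Maskit's theorem, it is normally generated by powers of disjoint essential simple curves. The quotient of $\pi_1\Sigma$ by the curves themselves is torsion-free. So their normal closure is generated by all elements having a power in the kernel. It is thus $f$-invariant, and $f$ compresses.

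Otherwise the components are planes, and by Theorem~\ref{partner} they have partners. The group $\Pi^+$ permutes the planes transitively, preserving partnership. So the stabilizer $S\subset\Pi^+$ of a pair contains $\pi_1\Sigma$ with index two, and it is normalized by $\pi_1M_K$. It defines an orientation-reversing involution of $\Sigma$ commuting with $f$ up to isotopy. This involution has no fixed curves, as $f$ is pseudo-Anosov. So $S$ is the group of a closed surface with $\dim H^1(S;\F_2)=g+1$.

Now use $\F_2$-coefficients. By the five-term sequence, $H_2(G_0/G_0')$ and $H_2(W_\infty)$ have the same image in $H_2(G_0/\Phi)$. Since $H_2(W)=0$, the map $t-1$ is bijective on this image. The fundamental class of $S$ maps to a $t$-invariant element of it, hence to zero. So cup products vanish on the image of $H^1(G_0)$ in $H^1(S)$, and this image has dimension at most $(g+1)/2$. But its further image in $H^1(\Sigma)$ has dimension $g$, by the duality count in Proposition~\ref{lagr}. This contradicts $g\ge2$.
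\end{proof}

\begin{proof}[Proof of Theorem B]
By \cite{CG} and Freedman's theorem that a homotopy $4$-ball with boundary $S^3$ is homeomorphic to $B^4$, it suffices to show that if $K$ is slice then $f$ extends over a handlebody.

Assume (i). By the Fox--Milnor condition, $\Delta$ has no reciprocal irreducible factor, either over $\Q$ or over $\F_2$. In particular it has no cyclotomic factor. Take $C$ from the Main Theorem, and suppose $\p_-C$ is non-empty. The characteristic polynomial of the monodromy on $H_1(\p_-C)$ divides $\Delta$. So all reducing curves separate, and some piece $F$ has positive genus and at most one boundary component.

Let $w$ be the period of $F$, and $r$ the characteristic polynomial of its return map. Then $r(t^w)$ divides $\Delta$. So the return map does not have finite order. Also $w$ is odd, since otherwise $r(t^w)$ is a square modulo $2$. If $F$ were a torus, then $r\equiv t^2+t+1$ modulo $2$. Then $r(t^w)$ would be divisible modulo $2$ by a cyclotomic polynomial of order a power of $3$, which is irreducible over $\F_2$ and reciprocal. So $F$ is pseudo-Anosov.

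The involution $\iota$ preserves the orbit of $F$, since otherwise $r(t^w)^2$ divides $\Delta$. As $w$ is odd, $\iota(F)=F$. So $\chi(F)$ is even, and $F$ is closed, of genus $g\ge2$. The $\iota$-coinvariants of $H_1(F;\F_2)$ have dimension at most $g+1$. Hence $1+\iota$ is a non-zero endomorphism of square zero that commutes with the return map. It follows that $r$ has a repeated factor modulo $2$, a contradiction.

Assume (ii). The only proper non-zero invariant subspaces of $H_1(\Sigma;\Q)$ are two Lagrangians. So $f$ cannot permute the summands of a non-trivial orthogonal decomposition: it would do so transitively, making $\Delta$ a polynomial in some $t^w$. No eigenvalue is a root of unity, and the genus is at least two. So $f$ is pseudo-Anosov, and by Theorem A it extends over a non-trivial compression body $C$. If $H_1(\Sigma)\to H_1(C)$ were injective, the components of $\p_-C$ would give an orthogonal decomposition of the kind just excluded. So the kernel is a Lagrangian, and $C$ is a handlebody.
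\end{proof}

\begin{proof}[Proof of Theorem C]
The closed fiber is the union of the fibers $F_i$ of the $K_i$ and a planar surface on which $f$ is the identity. We claim that each $F_i$ injects into $\Pi$.

Put $H=H_1(W_\infty;\Q)$. The module $H_1(F_i;\Q)$ is simple and not isotropic, so it injects into $H$. By Proposition~\ref{loop}, it remains to show that a separating curve in $F_i$, cutting off genus $g>0$, is non-trivial in $G_1/G_2$.

The kernel $R$ of the commutator map $\Lambda^2H\to(G_1/G_2)\otimes\Q$ is a quotient of $H_2(W_\infty;\Q)$, on which $t-1$ is bijective. So $t-1$ is bijective on $R\cap\Lambda^2H_1(F_i;\Q)$. The intersection form is a $t$-invariant functional, so it vanishes on this subspace. Its value on the class $\sum a_j\wedge b_j$ of our curve is $g$. This proves the claim.

In particular $n\ge2$, and the curves $\p F_i$ give a decomposition. The involution of Theorem~\ref{partner} preserves no $F_i$, since $\chi(F_i)$ is odd. If it exchanges $F_i$ and $F_j$, then the exteriors of $K_i$ and $K_j$ are homeomorphic by a map that reverses orientation and preserves the fibration class. By \cite{GL}, $K_j=-K_i$.
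\end{proof}

\section{Appendix: Some results on ordered groups}\label{app}

Here we prove (2.2), (2.3), (2.4) and Lemma~\ref{nocut}.

\begin{proof}[Proof of (2.2)]
Both statements are clear for the torsion-free nilpotent group $\Pi/N_2$. For $k\ge2$ there is a Magnus embedding
$$
\Pi/N_{k+1}\subset H_1(W_\infty,*;\K_k)\rtimes\Pi/N_k.
$$
Given an order on $\Pi/N_k$, order $\K_k$ by the sign of the leading coefficient, and order the vector space lexicographically. This order is invariant under $\Pi/N_k$. So the given order extends to $\Pi/N_{k+1}$, and by induction $\Omega\ne\emptyset$.

After clearing denominators, a finitely generated subgroup of $\Pi/N_{k+1}$ embeds in a wreath product $\Z^m\wr B$, with $B\subset\Pi/N_k$ finitely generated. This is residually finite by induction and Gruenberg's theorem \cite{Gr}. Since $\bigcap N_k=1$, the result follows.
\end{proof}

\begin{proof}[Proof of (2.3) and (2.4)]
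We use a device from \cite{EL}. Fix $o\in\Omega$. Let $\mathcal S_k$ be the ring of series whose support meets each coset of $N_k$ in a finite set. It maps homomorphically to $\Q((\Pi/N_k))$, which contains $\K_k$. A non-zero element of $\mathcal S_k$ has only one term in its leading $N_l$-coset when $l$ is large, and it is then invertible in $\mathcal S_l$. So $\bigcup\mathcal S_k$ is a skew field containing $\D$. Any matrix over $\D$ can thus be put in rank normal form by invertible matrices over $\mathcal S_k$, for all large $k$. This proves (2.3).

For (2.4), fix $k$ with $y\in\mathcal S_k$. We prove the statement for all elements of $\D_{N_j}\cap\mathcal S_k$ and all subgroups $B\subset N_j$, by descending induction on $j\le k$. For $j=k$ the support is finite.

For $j<k$, the field $\D_{N_j}$ is the Ore field of fractions of the crossed product $R=\D_{N_{j+1}}*(N_j/N_{j+1})$. Write $qy=r$ with $q,r\in R$ and $q\ne0$. Expand $y$ along the cosets of $N_{j+1}$, using representatives in $B$. By induction its coefficients lie in $\D_{B\cap N_{j+1}}$. So $y$ lies in the series completion of
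$$
R'=\D_{B\cap N_{j+1}}*\bigl(B/B\cap N_{j+1}\bigr).
$$
The ring $R$ is a free right $R'$-module. A basis consists of coset representatives times a basis of $\D_{N_{j+1}}$ over $\D_{B\cap N_{j+1}}$, and it stays independent over the completion of $R'$. Taking coordinates gives $q'y=r'$ with $q',r'\in R'$ and $q'\ne0$. So $y\in\D_B$.
\end{proof}

The next lemma is a form of Jaikin-Zapirain's $L^2$-subgroup rigidity for free groups \cite{J}. We include a proof, which also covers closed surfaces.

\begin{lem}\label{closure}
Let $S$ be the group of a compact orientable surface of negative Euler characteristic, with a bi-invariant order. If a non-constant tame function $S\to\Q$ is right invariant under a subgroup $T_0$, then $T_0$ lies in a finitely generated subgroup of infinite index.
\end{lem}

\begin{proof}
The tame right $T_0$-invariant functions form an algebra $\mathcal A$, closed under left translation. Let $T\supset T_0$ be the largest subgroup under which they are all right invariant. A tame function invariant under a finite index subgroup is constant, because no coset of a non-trivial subgroup is well-ordered. So $T$ has infinite index, and is free.

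Let $I$ be the augmentation ideal of $\Q S$, and let $J\subset I$ be the annihilator of $\mathcal A$. Distinct characters of an algebra are linearly independent. So $J$ is spanned by the differences $g-g'$ with $gT=g'T$. Thus $J$ is induced from the augmentation ideal of $T$, and is a free module whose rank is that of $T$.

Each $\al\in\mathcal A$ defines a homomorphism of left modules
$$
g-1\longmapsto\sum_{\s\in S}\bigl(\al(\s g)-\al(\s)\bigr)\s^{-1}
$$
from $I$ to the series field of the opposite order. The common kernel of these maps is $J$. So $I/J$ embeds in a $\D_S$-vector space $U$.

We claim that $\Tor_2^{\Q S}(\D_S,-)=0$ and $\Tor_1^{\Q S}(\D_S,U)=0$. For a free group $F$, the ring $\Q F$ is hereditary and $\D_F$ is a universal localization of it \cite{Le}. So the claim holds for $F$ \cite[Chapter~4]{Sc}. A closed surface group has the form $F\rtimes\Z$. Then $\D_S$ is an Ore localization of $\D_F*\Z$, and
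$$
\Tor_i^{\Q S}(\D_S,-)=\D_S\otimes_{\D_F*\Z}\Tor_i^{\Q F}(\D_F,-).
$$
This proves the claim.

It follows that $\Tor_1(\D_S,I/J)=0$. So $\D_S\otimes J$ embeds in the finite dimensional space $\D_S\otimes I$, and $T$ has finite rank.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nocut}]
Put $S=\Pi_P$. Choose $c>1$ in $S$, taking a generator of $x\cap S$ if $x$ is a cusp group. By (a), $\varphi(c^{-n}h)$ is eventually a constant, independent of $h$. Replace $\varphi$ by the indicator function of the set where it differs from this constant. If $x$ is a cusp group, replace it further by $h\mapsto\max_{j\ge0}\varphi(c^{-j}h)$. Conditions (a) and (b) persist, and $\varphi(c^{-n}h)=0$ for large $n$. It suffices to show that the new $\varphi|_S$ has well-ordered support.

Choose $a_k\in A_1$ and $b_k\in A_2$ with $\deg a_k=\deg b_k\to\infty$. We claim that we can make $\varphi(\s a_k)$ independent of $k$, for all $\s\in S$ at once. By (b), this is automatic unless $A_1\supset x_1\cap S$ and $\s x_1=x$. If $x$ is cyclic, there is at most one such $\s$, and we pass to a subsequence. If $x$ is a cusp group, these $\s$ form at most one coset $\langle c\rangle\s_0$. Each function $j\mapsto\varphi(c^j\s_0a_k)$ is then either zero or a single step from $0$ to $1$. Pass to a subsequence on which the same alternative holds. Then align the steps by multiplying each $a_k$ by a power of $\s_0^{-1}c\s_0\in A_1$. This proves the claim. Arrange the same for the $b_k$.

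Put $\beta(\s)=\varphi(\s b_k)$ and $s_k=a_kb_k^{-1}\in S$. The function $\beta$ is tame, and $\beta(\s s_k)=\varphi(\s a_k)$ is independent of $k$. So $\beta$ is right invariant under all the $s_1^{-1}s_k$. If $\beta$ is constant, it is zero, and (a) finishes the proof.

Otherwise, by Lemma~\ref{closure}, all the $s_k$ lie in one coset $Ts_1$, where $T$ is finitely generated and of infinite index in $S$. Such a subgroup of a fiber group is geometrically finite in $\mathbb H^3$ \cite{SS}. Fix $p\in\mathbb H^3$. The points $a_k^{-1}p$ and $b_k^{-1}p$ accumulate only at fixed points of $x_1$ and $x_2$ respectively, and these are distinct. So the geodesics between them pass within a bounded distance of $p$. Equivalently, the geodesic from $p$ to $s_kp$ passes within a bounded distance of $a_kp$.

Thus the points $a_kp$ lie in a fixed neighborhood of the convex hull of $Tp$. The quotient of this neighborhood by $T$ has finite volume. So it contains only finitely many points of the orbit $\G_Pp$, and the $a_k$ lie in finitely many cosets of $T$. This is impossible, since $\deg a_k\to\infty$.
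\end{proof}

\end{document}
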